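\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\len}{len}
\def\O{\mathcal{O}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\GL{{\rm GL}}
\def\GU{{\rm GU}}
\def\G{\mathbf{G}}
\def\L{\mathbf{L}}
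\def\X{\mathbf{X}}
\def\Y{\mathbf{Y}}
\def\w{\mathbf{w}}
\def\v{\mathbf{v}}
\def\E{\mathcal{E}}
\def\B{\mathcal{B}}
\def\PP{\mathcal{P}}
\def\I{\mathsf{I}}
\def\R{\mathsf{R}}

\title{Sectional rank and the simple modules of a block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ell$ be a prime and $b$ an $\ell$-block of a finite group, with a defect group $P$ of sectional rank at most $r$. We prove that there is a constant $C$, depending only on $\ell$ and $r$, such that $b$ has at most $C$ simple modules, its Cartan invariants are at most $C|P|$, and $\dim\Ext^n(S,T)\le C(n+1)^{r-1}$ for all simple modules $S,T$ in $b$. This proves the conjecture of Guralnick and Tiep on sectional rank and cohomology. If $P$ is abelian, the decomposition numbers are also at most $C$. For finite reductive groups of bounded rank in non-defining characteristic, we obtain bounds which depend neither on the field nor on $\ell$.
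\end{abstract}

\section{Introduction}

In \cite{HLZ}, Huang, Li and Zhang showed that the unipotent $\ell$-blocks of $\GL_n(q)$ satisfy the refinement of Brou\'e's abelian defect group conjecture due to Kessar and Linckelmann \cite{KL}. The defect groups there have the form $(C_{\ell^m})^w$, and the equivalences are built in the same way for every $m$. This suggests that the shape of a block is governed by the rank of its defect groups rather than by their order.

Brou\'e's conjecture does not make this precise: a derived equivalence does not preserve simple modules, and none is predicted for non-abelian defect groups. Donovan's conjecture, whose proof was recently given in the preprint \cite{OpenAI}, does control the simple modules, but only for one defect group at a time. A precise prediction is due to Guralnick and Tiep \cite{GT20}. Recall that the \emph{sectional rank} of an $\ell$-group is the largest rank of an elementary abelian section.

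\begin{conjecture}[Guralnick--Tiep]\label{conj}
Let $G$ be a finite group whose Sylow $\ell$-subgroups have sectional rank at most $r$, and let $S$ be a simple module over an algebraically closed field of characteristic $\ell$. Then $\dim H^n(G,S)$ is bounded in terms of $\ell$, $r$ and $n$.
\end{conjecture}

Guralnick and Tiep proved this for $n=1$, and reduced the general case to simple groups. Symonds \cite{Sy} proved that the $\ell$-groups of bounded sectional rank have only finitely many mod $\ell$ cohomology rings. In a related direction, Malle and Robinson \cite{MR} conjectured that a block whose defect groups have sectional rank $r$ has at most $\ell^r$ simple modules.

We use the following notation. Throughout, $\ell$ is a prime and $k$ is an algebraically closed field of characteristic $\ell$. The ring $\O$ is a complete discrete valuation ring of characteristic $0$ with residue field $k$, large enough for the groups at hand. We identify the blocks of $\O G$ and $kG$. For a block $b$, we write $l(b)$ for its number of simple modules, $d_{\chi S}$ and $c_{ST}$ for its decomposition numbers and Cartan invariants, and $h(\chi)$ for the height of $\chi\in\Irr(b)$. Our main result treats arbitrary pairs of simple modules in arbitrary blocks.

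\begin{theorem}\label{main}
For every prime $\ell$ and every $r\ge1$ there is a constant $C$ with the following property. Let $G$ be a finite group and $b$ a block of $kG$ with a defect group $P$ of sectional rank at most $r$. Then, for all simple $kGb$-modules $S,T$ and all $\chi\in\Irr(b)$,
\begin{enumerate}
\item[\rm(i)] $l(b)\le C$ and $|\Irr(b)|\le C|P|$;
\item[\rm(ii)] $\dim\Ext^n_{kG}(S,T)\le C(n+1)^{r-1}$ for all $n\ge0$;
\item[\rm(iii)] $d_{\chi S}\le C\ell^{h(\chi)}$;
\item[\rm(iv)] $c_{ST}\le C|P|$.
\end{enumerate}
\end{theorem}

Taking $G=P$ shows that each bound is best possible up to the constant. The proof uses the classification of finite simple groups.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[\rm(i)] Conjecture \ref{conj} holds.
\item[\rm(ii)] For given $\ell$ and $r$, the blocks in Theorem \ref{main} have only finitely many $\Ext$-quivers, and $\dim HH^n(kGb)\le C^4|P|(n+1)^{r-1}$.
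\item[\rm(iii)] The decomposition numbers of an $\ell$-block with abelian defect groups are bounded in terms of $\ell$ and the rank of the defect groups.
\end{enumerate}
\end{corollary}

The geometric part of the proof gives a statement which is also uniform in $\ell$, and which does not use the classification. For $H^1(G,S)$, a bound of this kind was found in \cite{GT11}.

\begin{theorem}\label{lie}
Let $\G$ be a connected reductive group in characteristic $p\ne\ell$, let $F$ be an endomorphism of $\G$ some power of which is a Frobenius endomorphism, and let $G=\G^F$. There is a constant $C$, depending only on $\dim\G$, such that every block $b$ of $kG$, with defect group $P$, satisfies
\[
l(b)\le C,\qquad \sum_S d_{\chi S}\le C,\qquad c_{ST}\le C|P|,\qquad \dim\Ext^n_{kG}(S,T)\le C^{n+1}.
\]
\end{theorem}

\begin{remark}
The proof of Theorem \ref{main} has four steps.

\noindent(i). We prove Theorem \ref{lie} in Section \ref{s3}. We compare the ordinary and the compactly supported cohomology of Deligne--Lusztig varieties. This produces a projective generator of $kG$ whose character is a bounded combination of Deligne--Lusztig characters.

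\noindent(ii). In Section \ref{s4} we reduce the isolated blocks of classical groups to bounded rank.

\noindent(iii). Jordan decomposition and Clifford theory then give bounds for all finite groups, in each fixed degree $n$ (Section \ref{s5}).

\noindent(iv). A system of parameters of bounded degrees in block cohomology turns these into the polynomial bound.
\end{remark}

\begin{remark}
The closest earlier work is \cite{OpenAI}. It implies Theorem \ref{main} with a constant depending on $|P|$, and it too separates groups of bounded rank from classical groups of large rank. Our proof does not use its results.

In bounded rank, \cite{OpenAI} obtains projective modules from tilting sheaves, following Eteve \cite{Et} and Zhu \cite{Zhu}. Proposition \ref{positive} is an elementary substitute for that construction. The use of a minimal Weyl group element comes from Bonnaf\'e and Rouquier \cite{BR03}.

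The exchange of runners in Section \ref{s4} goes back to Scopes \cite{Sc}, Jost \cite{Jo}, and Hiss and Kessar \cite{HK}. The runner moves of \cite{OpenAI} transport cones of projective characters and need not be equivalences. To control $\Ext$-groups we need all but boundedly many moves to be Morita equivalences, and we achieve this with a Gelfand--Graev idempotent. Step (iv) uses the Koszul construction of Benson and Carlson \cite{BC}.
\end{remark}

We do not prove Brou\'e's conjecture or its refinement. In Section \ref{s6} we show what Theorem \ref{main} says about the equivalences that they predict, and we extend it to non-split coefficient fields.

\section{Preliminaries}

\subsection{Notation}

The \emph{rank} of an $\ell$-group means its sectional rank, and the rank of a block is the rank of its defect groups. We write $\len M$ for the composition length of a module, $\len\chi=\sum_Sd_{\chi S}$, and $\PP_S$ for the projective cover of $S$. A \emph{basic set} of $b$ is a subset of $\Irr(b)$ whose reductions form a basis of the Grothendieck group of $kGb$. It contains a character of height zero, and every simple module occurs in the reduction of one of its members.

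Outside Section \ref{s3}, the prime $\ell$ is fixed and bounds may depend on it. A class of blocks is \emph{controlled} if there are constants $C,C_0,C_1,\dots$ such that every block $b$ in the class, with defect group $P$, satisfies
\[
l(b)\le C,\qquad \dim\Ext^n(S,T)\le C_n,\qquad \len\chi\le C\ell^{h(\chi)},\qquad \len\PP_S\le C|P|.
\]
It is \emph{strongly controlled} if moreover $\len\chi\le C$. We apply these words to a block which varies in a class.

A Morita equivalence over $\O$ preserves heights and the order of the defect groups, so it preserves these inequalities with the same constants. Both properties pass to tensor products of boundedly many blocks. Blocks of bounded defect with bounded Cartan invariants are strongly controlled, since their basic algebras have bounded dimension by the Brauer--Feit theorem.

\subsection{Cohomology of $\ell$-groups}

\begin{theorem}[Symonds \cite{Sy}]\label{symonds}
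As $Q$ runs over the finite $\ell$-groups of rank at most $r$, the graded rings $H^*(Q,\F_\ell)$ fall into finitely many isomorphism classes.
\end{theorem}

Hence the group algebras of $\ell$-groups of bounded rank are controlled, and strongly so if the groups are abelian. If $X$ is a finite group with Sylow $\ell$-subgroup $Q$, and $M$ is a $kX$-module, then
\begin{equation}\label{coh}
\dim H^n(X,M)\le \dim M\cdot\dim H^n(Q,k).
\end{equation}

\subsection{Normal subgroups}

\begin{lemma}\label{up}
Let $N$ be a normal subgroup of $G$, and let $b$ be a block of $G$ of bounded rank covering a controlled block $b'$ of $N$. Assume that $G/N$ is an $\ell$-group, or has bounded order, or is an $\ell'$-group. Then $b$ is controlled.
\end{lemma}

\begin{proof}
By the Fong--Reynolds theorem we may assume that $b'$ is $G$-stable. Let $P$ be a defect group of $b$, so that $D=P\cap N$ is one of $b'$. Put $m=|G:N|$.

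Consider the first two cases. If $G/N$ is an $\ell$-group, then $G=NP$ and $l(b)\le l(b')$, and simple $kGb$-modules restrict to $N$ without multiplicities. If $m$ is bounded, then $l(b)\le m\,l(b')$, and these restrictions have length at most $m$. In both cases $\Ext^j_{kN}(S,T)$ has bounded dimension for each $j$, and the Sylow $\ell$-subgroups of $G/N$ have bounded rank. The spectral sequence
\[
H^i(G/N,\Ext^j_{kN}(S,T))\Rightarrow\Ext^{i+j}_{kG}(S,T)
\]
and \eqref{coh} bound $\Ext^n_{kG}(S,T)$.

The module $\PP_S$ is a summand of a module induced from a projective indecomposable module of $b'$. So $\len\PP_S\le mC|D|$, and $m|D|$ equals $|P|$ in the first case and is at most $m|P|$ in the second. If $\chi\in\Irr(b)$ lies over $\psi$, then $\len\chi\le(\chi(1)/\psi(1))\len\psi$. In the first case $\chi(1)/\psi(1)=\ell^{h(\chi)-h(\psi)}$. In the second case $\chi(1)/\psi(1)\le m$ and $\ell^{h(\psi)}\le m\ell^{h(\chi)}$. So $b$ is controlled.

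Now let $G/N$ be an $\ell'$-group. Let $J$ be the normal subgroup of those elements of $G$ which act on $\O Nb'$ as inner automorphisms. Then $\O Jb'$ is the tensor product of $\O Nb'$ with a twisted group algebra of $J/N$. Thus every block of $J$ covering $b'$ is Morita equivalent to $b'$, and it suffices to bound $|G:J|$.

Let $(D,e)$ be a maximal $b'$-Brauer pair, with inertial quotient $E$, and let $G_1=N\cdot(C_G(D)\cap N_G(D,e))$. Since $G=N\cdot N_G(D,e)$, the index $|G:G_1|$ divides $|\Aut(D)|$. By a theorem of Dade (\cite[\S12]{Da}, \cite[Theorem 3.13]{Mu}), $J$ is the kernel of a homomorphism $G_1\to\Hom(E,k^\times)$. Both $|G:G_1|$ and $|E|$ are prime to $\ell$, and the $\ell'$-part of $|\Aut(D)|$ divides $|\GL_r(\ell)|$ if $D$ has rank at most $r$. So $|G:J|\le|\GL_r(\ell)|^2$.
\end{proof}

\begin{lemma}\label{down}
Let $b$ be a controlled block of $G$ of bounded rank.
\begin{enumerate}
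\item[\rm(i)] If $Z$ is a central subgroup of $G$, then a block of $G/Z$ dominated by $b$ is controlled.
\item[\rm(ii)] If $N$ is a normal subgroup of bounded index $m$, then a block $b'$ of $N$ covered by $b$ is controlled.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $Z$ is an $\ell$-group. Passing to $G/Z$ preserves simple modules and heights, and divides both $|P|$ and the Cartan invariants by $|Z|$. There is a spectral sequence with $E_2^{i,j}=\Ext^i_{k[G/Z]}(S,T)\otimes H^j(Z,k)$ converging to $\Ext^{i+j}_{kG}(S,T)$. It gives
\[
\dim E_2^{n,0}\le\dim\Ext^n_{kG}(S,T)+\sum_{t\ge2}\dim E_2^{n-t,t-1},
\]
and we conclude by induction on $n$.

(ii) Every simple module $S$ of $b'$ lies under a simple module $\tilde S$ of $b$, and $\len\Res\tilde S\le m$. The space $\Ext^n_{kN}(S,T)$ is a summand of $\Ext^n_{kG}(\tilde S,\Ind T)$, and $\len\Ind T\le m$. The module $\PP_S$ is a summand of $\Res\PP_{\tilde S}$, and $|P|\le m|P\cap N|$. Finally, every $\psi\in\Irr(b')$ lies under some $\chi\in\Irr(b)$, with $\len\psi\le m\len\chi$ and $\ell^{h(\chi)}\le m\ell^{h(\psi)}$.
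\end{proof}

\subsection{Truncated induction and restriction}

Let $H\le G$, and let $U$ be an $\ell'$-subgroup of $G$ normalised by $H$, with $U\cap H=1$. Let $e\in\O U$ be the idempotent of an $H$-stable linear character of $U$. Let $b$ and $b'$ be blocks of $G$ and $H$. The bimodule $b\,\O G\,eb'$ defines an exact functor $\I$ from $b'$ to $b$, which is left and right adjoint to the exact functor $\R:M\mapsto eb'M$. Assume that there are basic sets $\B$ of $b$ and $\B'$ of $b'$ with $\R(\B)\subseteq\Z\B'$ and $\I(\B')\subseteq\Z\B$.

\begin{lemma}\label{transfer}
\begin{enumerate}
\item[\rm(i)] If $\R$ induces a bijection $\B\to\B'$, then it is a Morita equivalence over $\O$.
\item[\rm(ii)] Assume that $|\B|$ is bounded, and that $\R\chi$ has boundedly many constituents, counted with multiplicity, for $\chi\in\B$. Assume that some $\chi_0\in\Irr(b)$ satisfies
\[
|G|_\ell/\chi_0(1)_\ell=|H|_\ell/(\R\chi_0)(1)_\ell=|D|,
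\]
where $D$ is a defect group of $b'$. If $b'$ is strongly controlled, then so is $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By adjunction $\I$ induces the inverse bijection. So $\I$ and $\R$ induce mutually inverse maps between the Grothendieck groups over $k$. Their matrices have non-negative integer entries, hence are permutation matrices. The unit and the counit are therefore isomorphisms on simple modules, and by exactness on all modules over $k$. Nakayama's lemma gives the statement over $\O$.

(ii) The central element $z=b\,{\rm Tr}_{UH}^G(eb')$ acts on $\chi_0$ by the unit $|G:UH|(\R\chi_0)(1)/\chi_0(1)$. So $z$ is invertible in $Z(\O Gb)$, and every module $M$ of $b$ is a summand of $\I\R M$. In particular $\R$ kills no non-zero module, and $\Ext^n_{kG}(S,T)$ embeds in $\Ext^n_{kH}(\R S,\R T)$.

For $\chi\in\B$, the number $\len\R\chi$ is bounded. It is an upper bound for $\len\chi$, and for $\len\R S$ whenever $d_{\chi S}\neq0$. This bounds the $\Ext$-groups of $b$.

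For $\psi\in\B'$, the character $\I\psi$ has boundedly many constituents, all in $\B$. So $\I$ sends simple modules to modules of bounded length, and it multiplies lengths by a bounded factor. Every $\chi\in\Irr(b)$ is a constituent of $\I\psi$ for some $\psi\in\Irr(b')$, and every $\PP_S$ is a summand of some $\I\PP_T$. Since $|D|$ is at most the order of a defect group of $b$, the remaining inequalities follow.
\end{proof}

\section{On reductive groups of bounded rank}\label{s3}

Keep the notation of Theorem \ref{lie}. In this section, ``bounded'' means bounded in terms of $\dim\G$ alone. Let $q$ be the absolute value of the eigenvalues of $F$ on the character group of an $F$-stable maximal torus. Since $|G|\le(q+1)^{\dim\G}$, we may assume that $q$ exceeds any given bound.

\subsection{Deligne--Lusztig varieties}

Let $\mathcal W$ be the set of sequences $\w=(\sigma_1,\dots,\sigma_m)$ of simple reflections whose length $m=|\w|$ is at most the number of positive roots. Write $\v<\w$ if $\v$ is a proper subsequence of $\w$. Let $\Y(\w)\to\X(\w)$ be the Deligne--Lusztig varieties of $\w$, as in \cite{BR03}. This map is an \'etale covering with group $T_\w=\mathbf T^{\sigma_1\cdots\sigma_mF}$, where $\mathbf T$ is a maximally split maximal torus.

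For $m\ge1$ these are ordinary Deligne--Lusztig varieties for the group $\G^m$ with the endomorphism $(g_1,\dots,g_m)\mapsto(g_2,\dots,g_m,F(g_1))$. They are smooth of dimension $m$. They are affine, because the criterion of \cite[Theorem 9.7]{DL} holds for $\G^m$ when $q$ is large.

Put
\[
A_\w=R\Gamma_c(\Y(\w),k),\qquad A'_\w=R\Gamma(\Y(\w),k).
\]
These are perfect complexes of $kG$-modules, dual to each other up to a shift. As $\Y(\w)$ is affine and $kG$ is self-injective, the minimal complex of projective modules representing $A_\w$ lies in degrees $[m,2m]$, and that of $A'_\w$ lies in degrees $[0,m]$.

The class of $A_\w$ has character $\rho_\w=\sum_{\theta\in\Irr(T_\w)}R_\w(\theta)$. We use three facts from \cite[\S\S6--7]{DL}. Each $R_\w(\theta)$ has bounded norm. A given $\chi\in\Irr(G)$ occurs in $R_\w(\theta)$ for boundedly many $\theta$. The regular character of $G$ is a rational combination of the $\rho_\w$. The first two show that $\langle\chi,\rho_\w\rangle$ is bounded.

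For a character $\theta:T_\w\to k^\times$, put
\[
D_{\w,\theta}=A_\w\otimes^{L}_{kT_\w}\theta,\qquad D'_{\w,\theta}=A'_\w\otimes^{L}_{kT_\w}\theta.
\]
These compute the two cohomologies of a local system of rank one on $\X(\w)$. So the first has cohomology in degrees $[m,2m]$, and the second in degrees $[0,m]$. The class of $D_{\w,\theta}$ is the reduction of a Deligne--Lusztig character.

\begin{lemma}\label{boundary}
\begin{enumerate}
\item[\rm(i)] The cone $B_\w$ of $A_\w\to A'_\w$ is an iterated extension of at most $3^m$ complexes $(A_\v\otimes^L_{kN}k)[-i]$, where $\v<\w$, $N\le T_\v$ and $0\le i\le m$.
\item[\rm(ii)] The cone of $D_{\w,\theta}\to D'_{\w,\theta}$ is an iterated extension of at most $3^m$ shifts of complexes $D_{\v,\theta'}$ with $\v<\w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j:\X(\w)\to\overline\X(\w)$ be the Bott--Samelson compactification. Its boundary is a normal crossings divisor with $m$ components, each stable under $G$. The boundary strata are the $\X(\v)$, where $\v$ is obtained by deleting a non-empty set $I$ of entries of $\w$.

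Let $\mathcal F$ be the direct image of the constant sheaf $k$ on $\Y(\w)$. It is tamely ramified. The complex $B_\w$ is the cohomology of the boundary with coefficients in $Rj_*\mathcal F$. So it is an iterated extension of the complexes $R\Gamma_c(\X(\v),R^ij_*\mathcal F)[-i]$.

By the main theorem of \cite{BR09}, the part of the normalisation of $\overline\X(\w)$ in $\Y(\w)$ which lies over $\X(\v)$ is $\Y(\v)/N$ for some $N\le T_\v$, up to a purely inseparable morphism. Thus $R\Gamma_c(\X(\v),j_*\mathcal F)=A_\v\otimes^L_{kN}k$.

The tame inertia group along $\X(\v)$ is $\hat\Z^{p'}(1)^I$, and both $G$ and the monodromy of $\X(\v)$ act trivially on it. The kernel of its map to $T_\w$ is open, so the cohomology of this kernel is an exterior algebra on $|I|$ generators. By Shapiro's lemma, the restriction of $R^ij_*\mathcal F$ to $\X(\v)$ is a sum of $\binom{|I|}{i}$ copies of that of $j_*\mathcal F$. Since $\sum_I2^{|I|}\le3^m$, this proves (i).

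The proof of (ii) is the same; see also \cite[\S7]{BR03}. If $\theta$ is non-trivial on the inertia group, the stratum contributes nothing. Otherwise it contributes $2^{|I|}$ shifts of the complex attached to a character of $T_\v/N$.
\end{proof}

\subsection{Multiplicities}

For a simple $kG$-module $S$, let $a^i_\w(S)=\dim\Hom_{D^b(kG)}(A_\w,S[-i])$. This is the multiplicity of $\PP_S$ in degree $i$ of the minimal complex of $A_\w$. Put $a_\w(S)=\sum_ia_\w^i(S)$. Since the regular character is a combination of the $\rho_\w$, every $S$ satisfies $a_\w(S)>0$ for some $\w$.

\begin{proposition}\label{positive}
The numbers $\len\chi$, for $\chi\in\Irr(G)$, and the numbers $a_\w(S)$ are bounded.
\end{proposition}

\begin{proof}
Let $m=|\w|$ and $m<i\le2m$. Then $\Hom(A'_\w,S[-i])=0$, so
\[
a^i_\w(S)\le\dim\Hom(B_\w,S[1-i]).
\]
For $N\le T_\v$ we have
\[
\RHom_{kG}(A_\v\otimes^L_{kN}k,S)=\RHom_{kN}(k,\RHom_{kG}(A_\v,S)).
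\]
The complex $\RHom_{kG}(A_\v,S)$ has cohomology of total dimension $a_\v(S)$, in a bounded range of degrees. The group $N$ is abelian with at most $\dim\G$ generators, so \eqref{coh} gives $\dim H^t(N,M)\le(t+1)^{\dim\G}\dim M$. By Lemma \ref{boundary}(i) there is therefore a bounded integer $K$, independent of $S$, such that
\[
2\sum_{i>m}a^i_\w(S)\le K\sum_{\v<\w}a_\v(S).
\]
The coefficient of $\PP_S$ in the virtual projective character $(-1)^m\rho_\w$ is $\sum_{i\ge m}(-1)^{i-m}a^i_\w(S)$. Hence
\[
a_\w(S)\le\big(\text{coefficient of $\PP_S$ in $(-1)^m\rho_\w$}\big)+K\sum_{\v<\w}a_\v(S).
\]
Define recursively
\[
\Phi_\w=(-1)^{|\w|}\rho_\w+K\sum_{\v<\w}\Phi_\v,\qquad \Phi=\sum_{\w\in\mathcal W}\Phi_\w.
\]
By induction on $|\w|$, the coefficient of $\PP_S$ in $\Phi_\w$ is at least $a_\w(S)$. So the coefficient $\varphi(S)$ of $\PP_S$ in $\Phi$ is at least $\sum_\w a_\w(S)\ge1$.

On the other hand, $\Phi$ is a combination of the $\rho_\w$ with bounded coefficients. Thus $\sum_Sd_{\chi S}\,\varphi(S)=\langle\chi,\Phi\rangle$ is bounded for every $\chi$. This bounds $\len\chi$. Choosing $\chi$ with $d_{\chi S}\ne0$, it also bounds $\varphi(S)$.
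\end{proof}

\begin{proposition}\label{length}
The cohomology of $D_{\w,\theta}$ and of $D'_{\w,\theta}$ has bounded length.
\end{proposition}

\begin{proof}
We use induction on $m=|\w|$. By Lemma \ref{boundary}(ii), the cone of $D_{\w,\theta}\to D'_{\w,\theta}$ has cohomology of bounded length. As $H^i(D'_{\w,\theta})=0$ for $i>m$, this bounds the length of $H^i(D_{\w,\theta})$ for $i>m$. The class of $D_{\w,\theta}$ has bounded coefficients in the basis of simple modules, by Proposition \ref{positive}. So the remaining group $H^m(D_{\w,\theta})$ has bounded length. The statement for $D'_{\w,\theta}$ follows from the triangle.
\end{proof}

\subsection{Proof of Theorem \ref{lie}}

The bound on $\sum_Sd_{\chi S}$ is Proposition \ref{positive}.

\emph{The $\Ext$-groups.} Let $S$ be simple, and choose $\w$ of minimal length $m$ with $a_\w(S)>0$. Then $\RHom(B_\w,S)=0$ by Lemma \ref{boundary}(i), so $\RHom(A'_\w,S)\cong\RHom(A_\w,S)$. Comparing the two ranges of degrees, we see that $\RHom(A'_\w[m],S)$ is a non-zero $kT_\w$-module placed in degree $0$. A character $\theta$ in its socle gives a non-zero morphism
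\[
\Delta:=D'_{\w,\theta}[m]\longrightarrow S.
\]
Since $\Delta$ has cohomology in degrees $\le0$, this morphism is surjective on $H^0$. Complete it to a triangle $\Delta'\to\Delta\to S$. Then $\Delta'$ has cohomology in degrees $\le0$, of total length at most a bounded number $M$ by Proposition \ref{length}.

Let $T$ be simple. By duality, the cohomology of $\RHom(A'_\w[m],T)$ has total dimension $a_\w(T^*)$, and it lies in degrees $[0,m]$. Since $\RHom(\Delta,T)=\RHom_{kT_\w}(\theta,\RHom(A'_\w[m],T))$, we get
\[
\dim\Hom(\Delta,T[n])\le a_\w(T^*)(n+1)^{\dim\G}.
\]
Let $e_n$ be the largest dimension of an $\Ext^n$ between two simple modules. The triangle gives
\[
e_n\le C'(n+1)^{\dim\G}+M\max_{j<n}e_j
\]
with $C'$ bounded. Hence $e_n\le C^{n+1}$ for a bounded $C$.

\emph{The simple modules.} By \cite{BM}, $b$ lies in a union of blocks $\E_\ell(G,s)$, where $s$ is a semisimple $\ell'$-element of the dual group. The part of the regular character in $\E_\ell(G,s)$ is a rational combination of Deligne--Lusztig characters. On $\ell$-regular elements, $R_\w(\theta)$ agrees with $R_\w(\theta_{\ell'})$. So every simple module of $b$ occurs in the reduction of a character of the Lusztig series $\E(G,s)$. This series has boundedly many elements, so $l(b)$ is bounded.

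\emph{The Cartan invariants.} By Brauer's formula, $|\Irr(b)|=\sum l(e)$, where the sum is over the at most $|P|$ classes of $b$-Brauer elements $(u,e)$. The group $C_G(u)$ has the normal subgroup $C^\circ_\G(u)^F$, whose index is at most the order of the Weyl group. So $l(e)$ is bounded by the previous paragraph. Thus $|\Irr(b)|/|P|$ is bounded, and so is $c_{ST}/|P|=\sum_\chi d_{\chi S}d_{\chi T}/|P|$. \hfill$\square$

\section{On blocks of classical groups with bounded weights}\label{s4}

In this section $\ell$ is odd and prime to $q$. We consider a block $b$ in $\E_\ell(G,s)$ in one of two situations.
\begin{enumerate}
\item[(A)] $G=G_n$ is $\GL_n(q)$ or $\GU_n(q)$, with $\varepsilon=1$ or $-1$ respectively; $\ell\nmid q-\varepsilon$; and $s=1$.
\item[(B)] $G=G_n=\G_n^F$ has type $B_n$, $C_n$, $D_n$ or ${}^2D_n$, and $s$ is an isolated $\ell'$-element of the dual group.
\end{enumerate}
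In (B) we choose $\G_n$ as follows. Its character group has a basis $e_1,\dots,e_n,x,y,z$, with dual basis $f_1,\dots,f_n,x^*,y^*,z^*$. For $i<n$ the simple roots and coroots are $e_i-e_{i+1}$ and $f_i-f_{i+1}$. The last pair is
\[
(e_n,\,2f_n-y^*),\qquad(2e_n-x,\,f_n),\qquad(e_{n-1}+e_n-x,\,f_{n-1}+f_n-y^*-z^*)
\]
in types $B$, $C$, $D$ respectively. In type $D$ the graph automorphism sends $e_n,y,z$ to $x-e_n$, $z+e_n$, $y+e_n-x$, and fixes the other basis elements.

Then $\G_n$ has simply connected derived subgroup and a connected centre of dimension $3$, and $|Z(\G_n)^F|$ does not depend on $n$. For $m\le n-2$, the group $\GL_m(q)\times G_{n-m}$ is a split Levi subgroup of $G_n$.

In (B), the eigenvalues of $s$ on the natural module of the dual group lie in a set $\{\lambda,-\lambda\}$. Up to isogeny and a central torus, its centraliser $C(s)$ is a product of at most two groups of type $B$, $C$ or $D$ over $\F_q$, or one such group over $\F_{q^2}$. We call these groups the \emph{factors}, and write $\F_{q_1}$ for their field. In (A) the only factor is $G$.

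\subsection{Labels}

Jordan decomposition labels a character of $\E(G,s)$ by a partition in (A), and by a symbol for each factor in (B). We regard a label as a set $X$ of \emph{beads} in a set $\Omega$ of positions. It contains all sufficiently low positions and no sufficiently high ones, and we fix its shift once and for all. We need two translations $u$ and $v$ of $\Omega$, and an integer $Q\equiv1\pmod\ell$.

For partitions, $\Omega=\Z$ and $d$ is the order of $\varepsilon q$ modulo $\ell$. Put $Q=(\varepsilon q)^d$ and $v(a)=a-d$. Put $u(a)=a-1$ for $\GL_n(q)$ and $u(a)=a-2$ for $\GU_n(q)$.

For symbols, $\Omega=\Z\times\Z/2$ and $d$ is the order of $q_1^2$ modulo $\ell$. Put $u(a,i)=(a-1,i)$. If $\ell\mid q_1^d-1$, put $Q=q_1^d$ and $v(a,i)=(a-d,i)$. Otherwise put $Q=-q_1^d$ and $v(a,i)=(a-d,i+1)$. Let $\iota$ exchange the two rows. The pair $\{X,\iota X\}$ labels one unipotent character if $X\neq\iota X$. It labels two characters of equal degree if $X=\iota X$, except in rank $0$.

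We write $[X]$ for the sum of the characters labelled by $X$. The orbits of $v$ are the \emph{runners}. Sliding all beads down their runners gives the \emph{core} of $X$, and the number of steps is its \emph{weight}. A \emph{move} takes a bead $a$ to an empty position $u(a)$. We use the following known facts.
\begin{enumerate}
\item[(F1)] $\B=\Irr(b)\cap\E(G,s)$ is a basic set of $b$ (\cite{GH}).
\item[(F2)] Two characters of $\E(G,s)$ lie in the same block if and only if their labels have the same core, up to $\iota$, in each factor. The exception is that the two characters of a label $X=\iota X$ of weight $0$ lie in different blocks. The sum $w$ of the weights is the \emph{weight} of $b$, and the rank of $b$ is at least $w$ (\cite{FS82,FS89,CE99,KM15}).
\item[(F3)] Jordan decomposition commutes with Harish-Chandra restriction (\cite[\S4.7]{GM}), which is given in each factor by the branching rules for Weyl groups. The restriction of $[X]$ to a split Levi subgroup of the form $\GL_m\times(\text{a factor of smaller rank})$ is $\sum_Y\sigma_{X/Y}\boxtimes[Y]$. Here $Y$ runs over the labels obtained from $X$ by $m$ moves, and $\sigma_{X/Y}$ is the unipotent character of $\GL_m$ attached to the skew shape. By Pieri's rule, it contains the Steinberg character once if no bead moves twice, and otherwise not at all.
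\item[(F4)] For $\chi\in\E(G,s)$, the number $|G|_\ell/\chi(1)_\ell$ is $|Z(\G)^F|_\ell\prod(Q^j-1)_\ell$. The product is over all beads $a$ in the labels of $\chi$ and all $j\ge1$ such that $v^j(a)$ is empty (\cite{Ol}).
\end{enumerate}

\begin{proposition}\label{classical}
The blocks of bounded weight in {\rm(A)} and {\rm(B)} are strongly controlled.
\end{proposition}

Note that $d<\ell$, so $|\B|$ is bounded. We call $\ell$ \emph{linear} for $\GL_n(q)$, for $\GU_n(q)$ with $d$ even, and for symbols with $\ell\mid q_1^d-1$. Otherwise $\ell$ is \emph{unitary}. The two cases are proved separately.

\subsection{Linear primes}

Consider a factor, with core $\mu$ and weight $w_i$. Put $m_i=w_id$, except that $m_i=w_id/2$ for $\GU_n(q)$. Choose a split Levi subgroup $\L$ of $\G$ such that $C_{\L^*}(s)$ is obtained from $C(s)$ by splitting off $\GL_{m_i}$ from each factor. What remains of the factor then has the rank of $\mu$.

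Let $\psi_0\in\E(\L^F,s)$ be labelled by the trivial characters of the groups $\GL_{m_i}$ and by the cores. If $\mu=\iota\mu$ we choose one of the two characters, namely the one prescribed by $b$ when $w_i=0$. Let $b'$ be the block of $\psi_0$.

Either $\L$ has bounded rank, or $\L^F$ is the product of at most two general linear groups of bounded rank and a group $G_{n'}$. In the second case the component of $b'$ on $G_{n'}$ has a central defect group, by (F2) and (F4), and is Morita equivalent to the group algebra of that defect group. So $b'$ is strongly controlled by Theorem \ref{lie}.

We apply Lemma \ref{transfer}(ii) to Harish-Chandra restriction, with $H=\L^F$. For $\chi\in\B$, only the terms $Y=\mu$ and $Y=\iota\mu$ of (F3) survive in $\R\chi$. As the $m_i$ are bounded, $\R\chi$ has boundedly many constituents.

To define $\chi_0$, raise the highest bead of $\mu$ by $w_i$ steps along its runner, in each factor. For a symbol, use the highest bead of a row whose partition is at least as large as that of the other row. Call the result $X_0$. The skew shape $X_0/\mu$ is a single row. Moreover $\iota\mu$ cannot be obtained from $X_0$ by moves unless $\iota\mu=\mu$: the two rows would have the same charge, and the larger partition would be contained in the smaller. Hence $\R\chi_0=\psi_0$.

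By (F4), each factor contributes $\prod_{j\le w_i}(Q^j-1)_\ell$ to the defect of $\chi_0$. This is the $\ell$-part of the order of the corresponding group $\GL_{m_i}$. So $\chi_0$ and $\psi_0$ have the same defect. As $\psi_0$ has height zero, Lemma \ref{transfer}(ii) shows that $b$ is strongly controlled.

\subsection{Unitary primes}

Now $u$ permutes the runners in a single cycle. Its length is $d\ge3$ for $\GU_n(q)$. For symbols it is $2d$, and $\iota$ acts on the runners as $u^d$.

Fix a factor, and a core $\mu$ of $b$ in this factor. Let $t_\mu(\sigma)$ be the height of the highest bead of $\mu$ on the runner $\sigma$. Let $\eta\in\{1,2\}$ be the step of $u$, and put
\[
\delta(\sigma)=\big(t_\mu(\sigma)-\eta-t_\mu(u\sigma)\big)/d .
\]
These are integers with sum $-2$. If they are at most $5w+10$ for all runners of all factors, then they are bounded on both sides. In that case the cores have bounded rank, $n$ is bounded, and Theorem \ref{lie} applies. So assume that $\delta:=\delta(\rho)>5w+10$ for some runner $\rho$.

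Let $X$ be a label of $b$ with core $\mu$. Let ${\rm rem}(\sigma)$ be the number of beads $a$ on $\sigma$ with $u(a)$ empty, and let ${\rm add}(\sigma)$ be the number of empty positions $a$ on $\sigma$ with $u(a)$ occupied. Then ${\rm rem}(\sigma)-{\rm add}(\sigma)=\delta(\sigma)$. Starting from the core, each step along a runner increases ${\rm rem}(\sigma)$ by at most one. If $\delta(\sigma)\ge0$, it takes at least $\delta(\sigma)+1$ steps to make ${\rm add}(\sigma)$ positive, and symmetrically if $\delta(\sigma)\le0$. Therefore
\begin{equation}\label{rem}
{\rm rem}(\sigma)=\delta(\sigma)\ \text{ if }\delta(\sigma)\ge w,\qquad
{\rm rem}(\sigma)=0\ \text{ if }\delta(\sigma)\le-w,\qquad
{\rm rem}(\sigma)\le2w\ \text{ otherwise.}
\end{equation}
So exactly $\delta$ beads of $X$ can move from $\rho$, and moving them all exchanges the contents of $\rho$ and $u\rho$. Call the result $Y$, and its core $\nu$. The map $X\mapsto Y$ is a bijection onto the labels with core $\nu$ and the same weight as $X$. It preserves the product in (F4).

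\begin{lemma}\label{runner}
Let $Y'$ be obtained from $X$ by $\delta$ moves, no bead moving twice. Assume that the core of $Y'$ is $\nu$, or that the labels are symbols, $\mu\ne\iota\mu$, and the core of $Y'$ is $\iota\nu$. Then $Y'=Y$.
\end{lemma}

\begin{proof}
Let $m(\sigma)$ be the number of moves starting on $\sigma$. They change $t_\mu$ by $d\,\partial m$, where $\partial m(\sigma)=m(u^{-1}\sigma)-m(\sigma)$. The kernel of $\partial$ consists of the constant functions. It suffices to show that $m=\delta1_\rho$. If the core is $\nu$, then $m-\delta1_\rho$ is constant with sum zero, and we are done.

Assume that the core is $\iota\nu$, and put $g=m-\delta1_{\iota\rho}$. Then $t_{\iota\mu}-t_\mu=d\,\partial g$, and $g$ has sum zero. It follows that $g+\iota g=0$. Outside $\{\rho,\iota\rho\}$ the function $g$ is non-negative, hence zero. Thus
\[
m=\gamma1_\rho+(\delta-\gamma)1_{\iota\rho},\qquad g=\gamma(1_\rho-1_{\iota\rho}),\qquad 0<\gamma\le\delta,
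\]
where $\gamma\ne0$ because $\mu\ne\iota\mu$. We also have $\delta(\iota\rho)-\delta=g(u^{-1}\rho)-2g(\rho)+g(u\rho)$.

Suppose $d\ge2$. Then $\delta(\iota\rho)=\delta-2\gamma$. No move starts on $u\iota\rho$, so $\delta-\gamma\le{\rm rem}(\iota\rho)$. We apply \eqref{rem}. If $\delta-2\gamma\ge w$, we get $\gamma\le0$, which is false. If $|\delta-2\gamma|<w$, we get $(\delta-w)/2<\delta-\gamma\le2w$, which is also false. So ${\rm rem}(\iota\rho)=0$ and $\gamma=\delta$, as required.

Suppose $d=1$. There are two runners, so $-2-\delta=\delta(\iota\rho)=\delta-4\gamma$. Hence $(\delta-1)/2$ beads move from $\iota\rho$. Put $t=t_\mu(\iota\rho)$, so that $t<t_\mu(\rho)$. The label $X$ contains every position of height at most $t-w$, and has no bead on $\iota\rho$ above height $t+w$. A bead which moves lies above an empty position of its row. So at most $2w$ beads move from $\iota\rho$, a contradiction.
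\end{proof}

We now realise the exchange by a functor. Let $m=\delta$, unless the labels are symbols and $\mu=\iota\mu$. In that case $\delta(\iota\rho)=\delta$, which forces $d\ge2$. We then take $m=2\delta$, and redefine $Y$ and $\nu$ by exchanging both $\rho$ with $u\rho$ and $\iota\rho$ with $u\iota\rho$. The new map $X\mapsto Y$ commutes with $\iota$, and $\nu=\iota\nu$. The first paragraph of the proof of Lemma \ref{runner} shows that $Y$ is the only label with core $\nu$ obtained from $X$ by $m$ moves.

Split off $\GL_m$ from the chosen factor. The corresponding split Levi subgroup of $G$ is $G'\times H$, where $H=G_{n'}$ and $G'$ is a general linear group. Write $s=(s_1,s')$ accordingly. Since $Y$ has at least $\delta$ addable boxes, what remains of the factor has rank at least $\delta-2$. So $(H,s')$ is again in situation (A) or (B). The eigenvalues of $s$ and $s'$ determine those of $s_1$.

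Let $U$ be generated by the unipotent radical of the parabolic subgroup and by the upper unitriangular subgroup of $G'$. Let $e$ be the idempotent of a linear character of $U$ which is trivial on the former and generic on the latter. Multiplication by $e$ is Harish-Chandra restriction followed by taking Whittaker vectors for $G'$. In the series of $s_1$, only the character labelled by the Steinberg character has Whittaker vectors, and they form a line.

Let $b'$ be the block of $H$ in the series of $s'$ with core $\nu$ in the chosen factor, and with the data of $b$ in the other factor. By (F3) and Lemma \ref{runner},
\begin{equation}\label{XY}
\R[X]=[Y],
\end{equation}
the label in the other factor being unchanged. If the chosen factor has weight $0$ and $\nu=\iota\nu$, there are two candidates for $b'$, and \eqref{XY} refers to their sum, and to the sum of the two blocks of $G$ with core $\mu$ if $\mu=\iota\mu$. We then choose $b'$ with $\R\neq0$ on $b$. There are three cases.

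\emph{Case 1: the labels are partitions, or $\mu\ne\iota\mu$ and $\nu\ne\iota\nu$.} Then $\R$ is a bijection of basic sets. It is a Morita equivalence by Lemma \ref{transfer}(i).

\emph{Case 2: $\mu=\iota\mu$.} We also have $\I[Y]=[X]$, by (F3) and adjunction. If $X=\iota X$, the matrix of $\R$ between the two characters in $[X]$ and the two in $[Y]$ has all row and column sums equal to $1$. So $\R$ is again a bijection of basic sets, and a Morita equivalence.

\emph{Case 3: $\mu\ne\iota\mu$ and $\nu=\iota\nu$.} For $\chi\in\B$, the character $\R\chi$ is irreducible or a sum of two characters of equal degree. Choose $\chi_0$ so that $\R\chi_0$ contains a character of height zero. Since $\ell$ is odd, (F4) shows that Lemma \ref{transfer}(ii) applies.

We repeat the construction with $b'$ in place of $b$. The weight is unchanged and $n$ decreases, so we reach a group of bounded rank. Once the core of a factor is fixed by $\iota$, it remains so. Hence Case 3 occurs at most twice, and all other steps preserve the constants. By Theorem \ref{lie}, $b$ is strongly controlled. This proves Proposition \ref{classical}. \hfill$\square$

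\section{Proof of Theorem \ref{main}}\label{s5}

\begin{proposition}\label{qs}
The blocks of bounded rank of quasi-simple groups are controlled.
\end{proposition}

\begin{proof}
We may discard finitely many groups, and so the sporadic groups and the exceptional covering groups. We may also discard the blocks of defect zero. For groups of Lie type in characteristic $\ell$, the remaining blocks have Sylow defect groups \cite{Hu}, and a bound on their rank leaves finitely many groups.

For alternating groups and their double covers, a bound on the rank bounds the weight, and so the defect. The Cartan invariants are then bounded: this holds for symmetric groups by \cite{Sc} and for their double covers in odd characteristic by \cite{Ke}, and it passes to subgroups of index $2$ and to central extensions of order $2$ when $\ell=2$.

It remains to treat the groups of Lie type in non-defining characteristic. By Lemma \ref{down}(i) we may take $G=\G^F$ with $\G$ simple and simply connected; this raises the rank by at most $2$. By Theorem \ref{lie} we may assume that $\G$ is classical of large rank.

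If $\ell$ is odd and the type is $B$, $C$ or $D$, we may replace $G$ by the group $G_n$ of Section \ref{s4}. Indeed $GZ(G_n)$ has index at most $4$ in $G_n$, and a block of $GZ(G_n)$ covering $b$ is isomorphic to $\O Gb\otimes\O Z(G_n)_\ell$. So Lemma \ref{down} applies, and the rank rises by at most $3$.

Let $b$ lie in $\E_\ell(G,s)$. Let $\L^*$ be the minimal Levi subgroup containing $C^\circ_{\G^*}(s)$, and let $\L$ be its dual. The component group of $C_{\G^*}(s)$ has order prime to $\ell$. It is cyclic in type $A$. It is trivial in the other types, since there either the centre of $\G$ is connected or $s$ has odd order. By \cite{BR03} and \cite[Theorem 1.1]{BDR}, $b$ is Morita equivalent over $\O$ to a block with isomorphic defect groups of a group $N$. Here $\L^F$ is normal in $N$, the quotient is an $\ell'$-group, and the block covers a block in $\E_\ell(\L^F,s)$.

Put $K=[\L,\L]^F$. As $\L^F/K$ is abelian, Lemma \ref{up} reduces us to a block of $K$ of bounded rank. The group $K$ is a direct product of simply connected classical groups $K_i$, and our block is a tensor product of blocks $b_i$. Boundedly many $b_i$ have positive defect, and the others are matrix algebras over $\O$. So it suffices to treat one $b_i$. Since $s$ is isolated in $\L^*$, the block $b_i$ is isolated, and it is unipotent if $K_i$ has type $A$ or if $\ell=2$.

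Suppose that $\ell=2$, or that $K_i={\rm SL}^\varepsilon_m(q')$ with $\ell\mid q'-\varepsilon$. Then the only unipotent block is the principal block (\cite{FS82}, \cite[Chapter 21]{CE04}). The rank of a Sylow $\ell$-subgroup tends to infinity with the Lie rank. So $K_i$ has bounded Lie rank, and Theorem \ref{lie} applies.

If $K_i={\rm SL}^\varepsilon_m(q')$ with $\ell\nmid q'-\varepsilon$, then restriction identifies $b_i$ with a unipotent block of $\GL^\varepsilon_m(q')$. In the remaining types we pass from $K_i$ to a group $G_n$ as above, unless $K_i$ has bounded Lie rank. We are then in situation (A) or (B). The weight is bounded by (F2), and Proposition \ref{classical} applies.
\end{proof}

\begin{proposition}\label{all}
The blocks of rank at most $r$ of all finite groups are controlled.
\end{proposition}

\begin{proof}
We use the reductions of Fong--Reynolds and K\"ulshammer--Puig, in the form \cite[Proposition 6.1]{AE}. They replace $b$ by a Morita equivalent block with isomorphic defect groups and with two further properties. Every block of a normal subgroup covered by $b$ is $G$-stable. If such a block is nilpotent, the subgroup lies in $Z(G)O_\ell(G)$.

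Put $R=O_\ell(G)$, a subgroup of $P$. Then $F^*(G)=RZN_1\cdots N_t$, where $Z$ is a central $\ell'$-subgroup and the $N_i$ are the components. Consider the components whose block covered by $b$ has a central defect group. Their product is normal in $G$ and its block is nilpotent, so there are none. Hence each $P\cap N_i$ is non-central in $N_i$, and $t\le r$.

The group $F^*(G)$ is a central quotient of $R\times Z\times N_1\times\dots\times N_t$. By Theorem \ref{symonds}, Proposition \ref{qs} and Lemma \ref{down}(i), its block covered by $b$ is controlled.

Let $G_1$ be the kernel of the action of $G$ on $R/\Phi(R)$ and on the set of components, and let $G_2=RC_{G_1}(R)$. Then $|G:G_1|\le r!\,|\GL_r(\ell)|$, and $G_1/G_2$ is an $\ell$-group. Since $F^*(G)$ contains its centraliser, $G_2/F^*(G)$ embeds in $\prod_i\Out(N_i)$. By the classification, this group is solvable of derived length at most $3$. So $F^*(G)$ is joined to $G$ by a normal series with at most eight factors, each of which is an $\ell$-group, an $\ell'$-group, or of bounded order. We conclude by Lemma \ref{up}.
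\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{all} gives (iii), (iv) and the bound on $l(b)$. The block $e$ of any $b$-Brauer element $(u,e)$ has rank at most $r$. So Brauer's formula $|\Irr(b)|=\sum l(e)$ gives the rest of (i).

For (ii) we may assume that $P\ne1$. Let $H^*(b)\subseteq H^*(P,\F_\ell)$ be the ring of elements stable under the fusion system of $b$. It is the intersection of the equalisers of pairs of graded ring homomorphisms $H^*(P,\F_\ell)\to H^*(P',\F_\ell)$ with $P'\le P$. By Theorem \ref{symonds} the rings involved fall into finitely many isomorphism classes. There are only finitely many graded homomorphisms between two of them, as they are finitely generated over $\F_\ell$. So there are finitely many possibilities for the graded ring $H^*(b)$.

By \cite{Li}, this ring is finitely generated, $H^*(P,\F_\ell)$ is finite over it, and it maps to $HH^*(kGb)$ so that $\Ext^*_{kG}(S,T)$ is finitely generated over $k\otimes H^*(b)$. Hence $H^*(b)$ has a homogeneous system of parameters $\zeta_1,\dots,\zeta_t$, with $1\le t\le r$, whose degrees $d_1,\dots,d_t$ are even and bounded.

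Put $M_0=S$, and define $M_i$ by triangles
\[
M_i\longrightarrow M_{i-1}\xrightarrow{\ \zeta_i\ }M_{i-1}[d_i]
\]
in $D^b(kGb)$. Write $e_n(M)=\dim\Hom(M,T[n])$. The long exact sequences give
\begin{equation}\label{koszul}
e_n(M_{i-1})\le e_{n-d_i}(M_{i-1})+e_n(M_i),\qquad e_n(M_i)\le e_n(M_{i-1})+e_{n+1-d_i}(M_{i-1}).
\end{equation}
For every simple $T$, the graded module $\Hom^*(M_t,T)$ is finitely generated over $k\otimes H^*(b)$ and killed by powers of the $\zeta_i$. So it is finite-dimensional, and $M_t$ is perfect.

The cohomology of $M_t$ lies in degrees $[-D,0]$, where $D=\sum d_i$. As $kGb$ is self-injective, $e_n(M_t)=0$ unless $0\le n\le D$. By the second inequality in \eqref{koszul} and Proposition \ref{all}, $\sum_ne_n(M_t)$ is bounded. By the first inequality, we have coefficientwise
\[
\sum_ne_n(S)x^n\le\frac{\sum_ne_n(M_t)x^n}{\prod_{i=1}^t(1-x^{d_i})}.
\]
The coefficient of $x^n$ in $\prod_i(1-x^{d_i})^{-1}$ is at most $(n+1)^{t-1}$. This proves (ii).
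\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), apply Theorem \ref{main}(ii) to the principal block; the other simple modules have no cohomology. The first statement of (ii) is immediate. The minimal bimodule resolution \cite{Ha} gives $\dim HH^n(kGb)\le\sum_{S,T}c_{ST}\dim\Ext^n(S,T)$, and the second statement follows. For (iii), all characters of the block have height zero by \cite{KM13}.
\end{proof}

\section{On derived equivalences and general coefficient fields}\label{s6}

Brou\'e's conjecture predicts derived equivalences for infinitely many abelian defect groups of each rank. On Grothendieck groups there are only finitely many possibilities for them.

\begin{proposition}
Consider the derived equivalences over $\O$ between blocks with abelian defect groups of rank at most $r$. The induced isomorphisms of Grothendieck groups over $k$, written in the bases of simple modules, form a finite set of matrices.
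\end{proposition}

\begin{proof}
By Theorem \ref{main}(i) and Corollary \ref{cor}(iii), there are finitely many possibilities for the set of rows of the decomposition matrix. The rows span the Grothendieck group. So the class of a simple module is an integer combination of reductions of irreducible characters, with the sum of the absolute values of the coefficients bounded. A derived equivalence sends each such reduction to another one, up to sign.
\end{proof}

As in \cite{KL} and \cite{HLZ}, one can drop the assumption that the field is large enough.

\begin{proposition}
Let $k_0$ be any field of characteristic $\ell$, and let $b$ be a block of $k_0G$ of rank at most $r$. With $C$ as in Theorem \ref{main}, $b$ has at most $C$ simple modules. For any two of them, $\Ext^n_{k_0G}(S,T)$ has dimension at most $C^2(n+1)^{r-1}$ over $\End_{k_0G}(T)$.
\end{proposition}

\begin{proof}
Let $k$ be an algebraic closure of $k_0$. The blocks of $kG$ in $b$ form one Galois orbit and have the same defect groups as $b$. A simple $k_0G$-module extends to the sum of a Galois orbit of simple $kG$-modules, each occurring once. This gives the first statement. The dimension in the second equals $\dim_k\Ext^n_{kG}(k\otimes S,T_1)$ for a simple summand $T_1$ of $k\otimes T$. At most $C$ summands of $k\otimes S$ lie in the block of $T_1$.
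\end{proof}

The bounds in Theorem \ref{lie} do not depend on $\ell$, which raises the following question. Our arguments do not answer it.

\begin{question}
Can the constant in Theorem \ref{main}{\rm(ii)} be chosen to depend on $r$ alone?
\end{question}

The corresponding statement for decomposition numbers is false.

\begin{example}
Let $\ell$ be odd, and let $E$ be the Heisenberg group over $\Z/(\ell-1)$, with centre $Z$. Let $E/Z\cong\F_\ell^\times\times\F_\ell^\times$ act naturally on $P=\F_\ell^2$, and put $G=P\rtimes E$. A faithful character $\zeta$ of $Z$ determines a block of $G$ with defect group $P$ and a single simple module, of dimension $\ell-1$. Let $\lambda$ be a character of $P$ which is non-trivial on both coordinates. Then $\Ind_{P\times Z}^G(\lambda\zeta)$ is irreducible of degree $(\ell-1)^2$. It has height zero and decomposition number $\ell-1$, although $P$ has rank $2$.
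\end{example}

\begin{thebibliography}{99}

\bibitem{AE} J. An, C. W. Eaton, Morita equivalence classes of blocks with extraspecial defect groups $p_+^{1+2}$, arXiv:2310.02150.

\bibitem{BC} D. J. Benson, J. F. Carlson, Projective resolutions and Poincar\'e duality complexes, Trans. Amer. Math. Soc. {\bf 342} (1994) 447--488.

\bibitem{BDR} C. Bonnaf\'e, J.-F. Dat, R. Rouquier, Derived categories and Deligne--Lusztig varieties II, Ann. of Math. {\bf 185} (2017) 609--670.

\bibitem{BR03} C. Bonnaf\'e, R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 97} (2003) 1--59.

\bibitem{BR09} C. Bonnaf\'e, R. Rouquier, Compactification des vari\'et\'es de Deligne--Lusztig, Ann. Inst. Fourier {\bf 59} (2009) 621--640.

\bibitem{BM} M. Brou\'e, J. Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, J. Reine Angew. Math. {\bf 395} (1989) 56--67.

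\bibitem{CE99} M. Cabanes, M. Enguehard, On blocks of finite reductive groups and twisted induction, Adv. Math. {\bf 145} (1999) 189--229.

\bibitem{CE04} M. Cabanes, M. Enguehard, Representation Theory of Finite Reductive Groups, Cambridge University Press, 2004.

\bibitem{Da} E. C. Dade, Block extensions, Illinois J. Math. {\bf 17} (1973) 198--272.

\bibitem{DL} P. Deligne, G. Lusztig, Representations of reductive groups over finite fields, Ann. of Math. {\bf 103} (1976) 103--161.

\bibitem{Et} A. Eteve, Tilting representations of finite groups of Lie type, preprint, 2024.

\bibitem{FS82} P. Fong, B. Srinivasan, The blocks of finite general linear and unitary groups, Invent. Math. {\bf 69} (1982) 109--153.

\bibitem{FS89} P. Fong, B. Srinivasan, The blocks of finite classical groups, J. Reine Angew. Math. {\bf 396} (1989) 122--191.

\bibitem{GH} M. Geck, G. Hiss, Basic sets of Brauer characters of finite groups of Lie type, J. Reine Angew. Math. {\bf 418} (1991) 173--188.

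\bibitem{GM} M. Geck, G. Malle, The Character Theory of Finite Groups of Lie Type, Cambridge University Press, 2020.

\bibitem{GT11} R. M. Guralnick, P. H. Tiep, First cohomology groups of Chevalley groups in cross characteristic, Ann. of Math. {\bf 174} (2011) 543--559.

\bibitem{GT20} R. M. Guralnick, P. H. Tiep, Sectional rank and cohomology, J. Algebra {\bf 558} (2020) 434--447.

\bibitem{Ha} D. Happel, Hochschild cohomology of finite-dimensional algebras, Lecture Notes in Math. {\bf 1404}, Springer, 1989, 108--126.

\bibitem{HK} G. Hiss, R. Kessar, Scopes reduction and Morita equivalence classes of blocks in finite classical groups I, II, J. Algebra {\bf 230} (2000) 378--423 and {\bf 283} (2005) 522--563.

\bibitem{HLZ} X. Huang, P. Li, J. Zhang, Descent of splendid Rickard equivalences in ${\rm GL}_n(q)$, arXiv:2302.12129.

\bibitem{Hu} J. E. Humphreys, Defect groups for finite groups of Lie type, Math. Z. {\bf 119} (1971) 149--152.

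\bibitem{Jo} T. Jost, Morita equivalence for blocks of finite general linear groups, Manuscripta Math. {\bf 91} (1996) 121--144.

\bibitem{Ke} R. Kessar, Blocks and source algebras for the double covers of the symmetric and alternating groups, J. Algebra {\bf 186} (1996) 872--933.

\bibitem{KL} R. Kessar, M. Linckelmann, Descent of equivalences and character bijections, Springer Proc. Math. Stat. {\bf 242} (2018) 181--212.

\bibitem{KM13} R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, Ann. of Math. {\bf 178} (2013) 321--384.

\bibitem{KM15} R. Kessar, G. Malle, Lusztig induction and $\ell$-blocks of finite reductive groups, Pacific J. Math. {\bf 279} (2015) 269--298.

\bibitem{Li} M. Linckelmann, Varieties in block theory, J. Algebra {\bf 215} (1999) 460--480.

\bibitem{MR} G. Malle, G. R. Robinson, On the number of simple modules in a block of a finite group, J. Algebra {\bf 475} (2017) 423--438.

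\bibitem{Mu} M. Murai, On blocks of normal subgroups of finite groups, Osaka J. Math. {\bf 50} (2013) 1007--1020.

\bibitem{Ol} J. B. Olsson, Remarks on symbols, hooks and degrees of unipotent characters, J. Combin. Theory Ser. A {\bf 42} (1986) 223--238.

\bibitem{OpenAI} OpenAI, Donovan's conjecture over algebraically closed fields, preprint, 2026, github.com/openai/math.

\bibitem{Sc} J. Scopes, Cartan matrices and Morita equivalence for blocks of the symmetric groups, J. Algebra {\bf 142} (1991) 441--455.

\bibitem{Sy} P. Symonds, Rank, coclass, and cohomology, Int. Math. Res. Not. (2021) 17399--17412.

\bibitem{Zhu} X. Zhu, Tame categorical local Langlands correspondence, preprint, 2025.

\end{thebibliography}
\end{document}
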